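# A short counting proof of the Scott–Sudakov bound on the cop number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lu and Peng, and Scott and Sudakov, proved that a connected $n$-vertex graph has cop number at most $n2^{-(1+o(1))\sqrt{\log_2 n}}$. We give a self-contained proof, about a page long, that uses only induction and the Cauchy–Schwarz inequality. It yields the stronger bound $O(n^{5/6}\log n)$. A short optional refinement gives $O(n^{3/4}\sqrt{\log n\log\log n})$, slightly improving a recent bound of Erde.

## 1. Introduction

In Cops and Robbers, some cops choose vertices of a finite connected graph $G$, and then a robber chooses a vertex. The two sides move alternately, cops first, with full information. On a side's turn, each of its members moves along an edge or stays put. The cops win if one of them ever shares a vertex with the robber. The *cop number* $c(G)$ is the least number of cops that can force a win. Meyniel conjectured that $c(G)=O(\sqrt n)$, where $n$ is the number of vertices.

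### Previous results

After bounds of Frankl [5] and Chiniforooshan [3], Lu and Peng [7] and Scott and Sudakov [9] independently proved
$$c(G)\le n\,2^{-(1+o(1))\sqrt{\log_2 n}}.\tag{1}$$
The proof in [9] first reduces to graphs of small diameter. It then places about $\sqrt{\log_2 n}$ random teams of cops, controlled by Chernoff estimates and a union bound over vertex sets. At each of a doubling sequence of time scales, it extracts a maximal non-expanding set and applies Hall's theorem. The proof of Frieze, Krivelevich and Loh [6], and the recent extension to vertex cover number [2], use the same multiscale matching argument.

In November 2026, Erde [4] proved the much stronger bound
$$c(G)=O\big(n^{3/4}\sqrt{\ln(\Delta+1)\ln n}\big),$$
where $\Delta$ is the maximum degree. He reports that Geneson independently obtained essentially the same bound by similar methods. Erde shows that one cop can catch a good fraction of any family of robber walks, and then adds cops greedily. The single-cop estimate is the main work. It uses randomized predictions of the robber's path, conditional mutual information, Kullback–Leibler divergence, the data-processing inequality, and an average over a family of interception schemes.

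### What is new

Our main contribution is a short elementary proof of the following bound.

**Theorem 1.** *Every connected graph $G$ on $n\ge2$ vertices satisfies*
$$c(G)\le n^{5/6}(1+\ln n)+1.$$

Since $2^{\sqrt{\log_2 n}}=n^{o(1)}$, the right side is less than $n2^{-\sqrt{\log_2 n}}$ for large $n$. Thus Theorem 1 implies (1) at full strength.

The new ingredient is Lemma 1, a product inequality obtained by exchanging the roles of cop and robber. Together with Cauchy–Schwarz, it replaces both the multiscale argument of [6, 7, 9] and the information theory of [4]. The proof has a single time scale and uses no randomness, expansion or matchings.

Two routine steps are known, and we prove both in full. The greedy covering of robber walks appears in [4]. The reduction to small diameter (Lemma 3) goes back to Aigner and Fromme [1] and Frankl [5]. Lemma 1 was suggested by the conservation law for directed information [8], but does not use it.

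Section 2 is the entire proof of Theorem 1. Section 3, which is not needed for (1), iterates the argument to replace $\ln n$ by $\ln\ln n$ in Erde's bound.

**Theorem 2.** *Every connected graph $G$ on $n\ge4$ vertices with maximum degree $\Delta$ satisfies*
$$c(G)=O\big(n^{3/4}\sqrt{\ln(\Delta+1)\ln\ln n}\big).$$

## 2. The proof

Let $G$ be connected with at most $n$ vertices. Write $N[v]$ for the set consisting of $v$ and its neighbours. A *walk of length $T$* is a sequence $(r_0,\dots,r_T)$ with $r_i\in N[r_{i-1}]$ for $1\le i\le T$. A *family* is a finite collection of walks of the same length, with repetitions allowed and counted.

We let the cops pass their first turn, so that in effect the robber moves first. A *strategy* for one cop consists of a starting vertex and a rule that determines his $i$th move from the robber's positions $r_0,\dots,r_i$. It *catches* the walk $(r_0,\dots,r_T)$ if the cop is at $r_T$ after $T$ moves.

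For families $A,B$ and a vertex $v$, define:

- $g(A,v)$, the largest number of walks in $A$ caught by a single strategy starting at $v$;
- $\langle A,B\rangle$, the number of pairs $(a,b)\in A\times B$ such that $a$ and $b$ end at the same vertex.

**Lemma 1.** *Let $A$ and $B$ be families of walks of length $T$. If all walks in $A$ start at $u$ and all walks in $B$ start at $v$, then*
$$\langle A,B\rangle\le g(A,v)\,g(B,u).$$

*Proof.* We use induction on $T$. For $T=0$, both sides equal $|A||B|$ if $u=v$, and both are $0$ otherwise.

Let $T\ge1$, and let $x$ range over $N[u]$ and $y$ over $N[v]$. Form $A^x$ by taking the walks in $A$ whose first step goes to $x$ and deleting their initial vertex. Form $B^y$ from $B$ in the same way. A cop at $v$ sees the robber step to $x$ and then chooses his own best step $y$. Hence
$$g(A,v)=\sum_x\max_y g(A^x,y),\qquad\text{and likewise}\qquad g(B,u)=\sum_y\max_x g(B^y,x).$$
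By induction, and then by bounding each factor by the corresponding maximum,
$$\langle A,B\rangle=\sum_{x,y}\langle A^x,B^y\rangle\le\sum_{x,y}g(A^x,y)\,g(B^y,x)\le g(A,v)\,g(B,u).\qquad\square$$

**Lemma 2.** *If $F$ is a family of walks of length $T\ge\operatorname{diam}(G)$, then some strategy catches at least $n^{-2/3}|F|$ of them.*

*Proof.* Let $M$ be the largest number of walks in $F$ caught by one strategy. Let $F_v$ consist of the walks in $F$ that start at $v$, and let $m_v$ be the largest number of walks in $F_v$ with a common last vertex. Then
$$\sum_u g(F_u,v)\le M\quad\text{for every }v,\qquad\qquad\sum_v m_v\le M.\tag{2}$$
The first inequality holds because a cop at $v$ can see the robber's start $u$ and then play optimally against $F_u$. The second holds because a cop who sees the robber start at $v$ has time to walk to the most popular last vertex of $F_v$.

Clearly $\langle F_u,F_v\rangle\le|F_u|\,m_v$. The geometric mean of this bound and that of Lemma 1 gives
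$$\langle F_u,F_v\rangle\le\sqrt{m_v\,g(F_u,v)}\cdot\sqrt{|F_u|\,g(F_v,u)}.$$
Sum over all ordered pairs $(u,v)$, and apply Cauchy–Schwarz and (2):
$$\langle F,F\rangle^2\le\Big(\sum_v m_v\sum_u g(F_u,v)\Big)\Big(\sum_u|F_u|\sum_v g(F_v,u)\Big)\le M^2\cdot|F|M.$$
On the other hand, if $e_w$ walks of $F$ end at $w$, then $\langle F,F\rangle=\sum_w e_w^2\ge|F|^2/n$. Therefore $M^3\ge|F|^3/n^2$. $\square$

**Lemma 3.** *Let $d,k\ge1$ be integers. If every connected induced subgraph of $G$ of diameter less than $d$ has cop number at most $k$, then $c(G)\le |V(G)|/(d+1)+k$.*

*Proof.* We use induction on $|V(G)|$. We may assume that $\operatorname{diam}(G)\ge d$, so there is a shortest path $P=v_0\dots v_d$. Define the *shadow* of a robber at $r$ to be $v_i$, where $i=\min\{d,\operatorname{dist}(v_0,r)\}$. The shadow moves at most one step along $P$ per turn. So a cop who walks along $P$ from $v_0$ eventually reaches the shadow, and can then end every move on it.

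A robber on $P$ is his own shadow. From then on he must therefore stay in one component $H$ of $G-V(P)$, or be caught. A further $c(H)$ cops can walk to their starting positions in $H$ and catch him there. By induction, $1+c(H)\le |V(G)|/(d+1)+k$ for every such $H$. $\square$

**Proof of Theorem 1.** Put $d=\lfloor n^{1/6}\rfloor$ and $k=\lceil n^{5/6}\ln n\rceil$. Let $H$ be a connected induced subgraph of $G$ of diameter less than $d$. It has at most $n^d$ walks of length $d-1$. Using Lemma 2 in $H$, choose $k$ strategies in turn, each catching at least an $n^{-2/3}$ fraction of the walks not yet caught. The number of walks left is at most
$$n^d(1-n^{-2/3})^k<\exp\big(d\ln n-kn^{-2/3}\big)\le1,$$
so there are none.

Give each strategy to one cop. However the robber plays, his first $d-1$ moves trace one of these walks, so he is caught. Thus $c(H)\le k$, and Lemma 3 gives
$$c(G)\le \frac n{d+1}+k\le n^{5/6}(1+\ln n)+1.\qquad\square$$

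This completes the proof of (1).

## 3. A refinement: the exponent 3/4

With slightly longer walks, the fraction in Lemma 2 improves to $1/(2\sqrt n)$.

**Lemma 4.** *Let $n\ge4$ and $d\ge1$ be integers, and put $j=\lceil\log_2\log_2 n\rceil$. Suppose that $G$ has at most $n$ vertices and diameter at most $d$. For every nonempty family $F$ of walks of length $jd$, some strategy catches at least $|F|/(2\sqrt n)$ of them.*

*Proof.* For any family $A$, put $M(A)=\max_v g(A,v)$ and $\|A\|=\langle A,A\rangle^{1/2}$, and let $A_v$ consist of its walks that start at $v$. Cauchy–Schwarz gives $\langle A_u,A_v\rangle\le\|A_u\|\|A_v\|$. Taking the geometric mean with Lemma 1 and using $\sqrt{ab}\le(a+b)/2$, we get
$$\langle A_u,A_v\rangle\le\tfrac12\big(g(A_u,v)\|A_v\|+g(A_v,u)\|A_u\|\big).$$
The first inequality in (2) holds for walks of any length. Summing over $u,v$ therefore gives
$$\|A\|^2\le M(A)\sum_v\|A_v\|.\tag{3}$$

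Write $M=M(F)$, which is positive. For $0\le i\le j+1$, let $\mathcal P_i$ be the partition of $F$ according to the $i$ positions $r_0,r_d,\dots,r_{(i-1)d}$. In particular, $\mathcal P_0=\{F\}$. Put $R_i=\sum_{A\in\mathcal P_i}\|A\|$. Then
$$R_0\ge |F|/\sqrt n\qquad\text{and}\qquad R_{j+1}\le|F|.$$

Fix $0\le i\le j$. For $A\in\mathcal P_i$, let $A^*$ be the family of tails $(r_{id},\dots,r_{jd})$ of its walks, with multiplicity. We claim that
$$\sum_{A\in\mathcal P_i}M(A^*)\le M.\tag{4}$$
This is trivial for $i=0$. For $i\ge1$, the cop knows the class $A$ at time $(i-1)d$. He can reach the best starting vertex for $A^*$ by time $id$, and then play optimally against $A^*$. This proves (4).

Passing to tails does not change last vertices, so it preserves norms. Also, splitting $A^*$ by starting vertex corresponds to splitting $A$ into classes of $\mathcal P_{i+1}$. Hence (3), Cauchy–Schwarz and (4) give
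$$R_i\le\sum_{A\in\mathcal P_i}\Big(M(A^*)\sum_v\|(A^*)_v\|\Big)^{1/2}\le\sqrt{MR_{i+1}}.$$
That is, $R_{i+1}/M\ge(R_i/M)^2$. With $z=|F|/(M\sqrt n)$, iteration yields
$$z^{2^{j+1}}\le (R_0/M)^{2^{j+1}}\le R_{j+1}/M\le z\sqrt n.$$
Since $2^{j+1}-1\ge\log_2 n$, this forces $z\le2$. $\square$

**Proof of Theorem 2.** With $j$ as in Lemma 4, put $L=(j+1)\ln(\Delta+1)$ and $d=\lceil n^{1/4}/\sqrt L\rceil$. Let $H$ be a connected induced subgraph of $G$ of diameter less than $d$. It has at most $(\Delta+1)^d$ vertices, and hence at most $(\Delta+1)^{(j+1)d}=e^{dL}$ walks of length $jd$.

Choosing strategies greedily as before, now by Lemma 4, gives $c(H)\le\lceil2dL\sqrt n\rceil$. By Lemma 3,
$$c(G)\le\frac n{d+1}+2dL\sqrt n+1\le3n^{3/4}\sqrt L+2L\sqrt n+1.$$
Since $L=O(\ln(\Delta+1)\ln\ln n)$ and $\Delta<n$, the theorem follows. $\square$
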